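\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Torsion over fields of bounded local degree]{Torsion of elliptic curves over number fields of bounded local degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
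We prove that an elliptic curve over a number field of degree $d$, whose local degrees at one fixed prime are bounded, has $O((\log d\,\log\log d)^2)$ rational torsion points, and that torsion of size $\gg\log d$ occurs over such fields. The upper bound applies to all number fields whose Galois group has bounded exponent.
\end{abstract}

\maketitle

\section{Introduction}

By Merel's theorem \cite{mer}, the torsion group of an elliptic curve over a number field of degree $d$ has order bounded in terms of $d$. The possible groups have been listed in small degrees, see \cite{maz1,kam,dehmz,dn2}. For large $d$ one asks instead how fast they grow. The bounds of Merel, Oesterl\'e and Parent \cite{mer,par} are exponential in $d$, and the conjectured bound is $O(d\log\log d)$ \cite{ccs}. Derickx and Stoll \cite{ds} obtain a conditional linear bound for torsion of prime order, and an announcement of Alp\"oge, described in \cite[\S1.4]{tur}, implies a bound $O(d^4)$ for such torsion. No bound that holds for all number fields can be smaller than $d\log\log d$, because of curves with complex multiplication \cite{bre}.

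Derickx and Najman \cite{dn} asked how the answer changes when the field is required to have a given Galois group, or a given behaviour at the infinite place, and they settled this for $d=3$. In that degree the restrictions remove at most two groups from the list. We show that for large $d$, a restriction on the Galois group or on the behaviour at a single finite place can make the torsion exponentially smaller.

Let $\ell$ be a prime and $L\subset\overline{\Q}_\ell$ a finite extension of $\Q_\ell$. We call a number field $K$ \emph{totally $L$-adic} if every embedding $K\to\overline{\Q}_\ell$ has image in $L$. For $L=\Q_\ell$ this says that $\ell$ splits completely in $K$. Since $\Q_\ell$ has only finitely many extensions of each degree, all fields whose local degrees at $\ell$ are at most a given number are totally $L$-adic for a single $L$. Put
$$T_L(d)=\sup\,\#E(K)_{\tors},$$
where $K$ runs over the totally $L$-adic fields of degree at most $d$ and $E$ over all elliptic curves over $K$. Our results are the following; throughout this list $d\ge3$.
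\begin{itemize}
\item[a)] For every $L$ we have (Theorems \ref{thm:upper} and \ref{thm:lower})
$$\log d\ \ll_L\ T_L(d)\ \ll_L\ (\log d\,\log\log d)^2 .$$
\item[b)] If $K$ has degree $d$ and the Galois group of its normal closure has exponent dividing $n$, then $\#E(K)_{\tors}\ll_n(\log d\,\log\log d)^2$ for every elliptic curve $E/K$. For example, over a compositum of $r\ge2$ cyclic cubic fields the torsion has order $O((r\log r)^2)$ (Theorem \ref{thm:galois}).
\item[c)] For a prime $p\ge17$ different from $\ell$, the least degree of a totally $\Q_\ell$-adic point of $Y_1(p)$ lies between $\frac12\exp(c\sqrt p/\ell)$ and $p^2\ell^{p+2}$, where $c>0$ is absolute (Theorems \ref{thm:upper} and \ref{thm:lower}).
\end{itemize}
Torsion over composita of quadratic or cubic fields has been classified for curves defined over $\Q$ \cite{fuj,dlns}. In b) there is no condition on the curve.

We do not prove the conjectured bound for arbitrary number fields, and we do not close the gap between the exponents $1$ and $2$ in a). The lower bound in a) is not claimed for the fields in b).

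\section{Strategy for bounding the degree of totally $L$-adic points}

Let $X/\Q$ be a curve with a rational point $\infty$, and let $q$ be a parameter on the $\ell$-adic residue disc of $\infty$. Suppose that $x$ is a point of degree $d$ all of whose conjugates lie in this disc, with parameters $q_1,\dots,q_d$. Every differential $\sum a_kq^k\,dq/q$ that comes from a rank zero quotient of the Jacobian gives a relation
$$\sum_{k\ge1}\frac{a_k}{k}\,(q_1^k+\dots+q_d^k)=0 .$$
Suppose that, among such differentials with integral coefficients, we can prescribe $a_1,\dots,a_n$ freely. If $n$ is a little larger than $d$, the relations force all $q_i$ to vanish. This is the formal immersion method of Mazur \cite{maz2} and Kamienny \cite{kam}, which Merel \cite{mer} applied to the winding quotient of $J_0(N)$.

We use the same relations when $d$ is far larger than $n$. They still say that the first $n/4$ or so power sums of the $q_i$ are $\ell$-adically much smaller than their individual terms. If the $q_i$ lie in a fixed field $L$, a polynomial of degree $O_L(\kappa)$ approximates, to precision $\kappa$, the function that is $1$ on the $q_i$ of least valuation and $0$ on the others. The number of $q_i$ of least valuation is therefore divisible by a power of $\ell$ that is exponential in $n$, and so $n\ll_L\log 2d$. The principle that congruences for many power sums force exponentially many variables is due to Arkhipov and Karatsuba \cite{ak}, who used it to construct forms without $\ell$-adic zeros.

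It remains to make $n$ large on $X_0(N)$. This amounts to the independence, modulo $\ell$, of the first Hecke translates of the modular symbol $\{\infty,0\}$. Parent \cite{par} proved it for about $N^{1/6}$ translates when $N$ is a prime power, and VanderKam \cite{vdk} reached $N^{1/2-\varepsilon}$ in characteristic zero. We follow Merel and Parent in working with the graph of Manin symbols, and we use the expansion of this graph to reach a constant times $\sqrt N$, over $\Z$ and for every $N$.

\begin{remark}
In general the map from $X_0(N)^{(d)}$ to the winding quotient has positive-dimensional fibres in our range, since $d$ can be much larger than the genus. What we prove is that the relevant fibres contain no suitable divisor that splits over $L$.
\end{remark}

\section{Previously known results}

We collect here the results that are used in the proofs. Write $S=S_2(\Gamma_0(N))$, and $S(\Z)$ for the forms $f=\sum a_k(f)q^k$ in $S$ with integer coefficients. Put $\omega_f=f\,dq/q$. By the theory of newforms $S=\bigoplus_gV_g$, where $g$ runs over the newforms of the levels $M\mid N$ and $V_g$ is spanned by the $g(kz)$ with $k\mid N/M$. Let
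$$S^0=\bigoplus_{L(g,1)\ne0}V_g .$$

\begin{theorem}[Kolyvagin--Logachev \cite{kl}; see also {\cite[Corollary 14.3]{kato}}]\label{thm:kl}
Let $g$ be a newform of weight $2$ on $\Gamma_0(M)$ with $L(g,1)\neq0$, and $A_g$ the corresponding quotient of $J_0(M)$. Then $A_g(\Q)$ is finite.
\end{theorem}

Let $H=H_1(X_0(N)(\C),\mathrm{cusps};\Z)$; it contains $H_1(X_0(N)(\C),\Z)$. The Hecke operators act on $H$ by
\begin{equation}\label{eq:hecke}
T_k\{\alpha,\beta\}=\sum_{\substack{ac=k\\(a,N)=1}}\ \sum_{b=0}^{c-1}\Big\{\frac{a\alpha+b}{c},\frac{a\beta+b}{c}\Big\},
\end{equation}
and $\int_{T_k\gamma}\omega_f=\int_\gamma\omega_{T_kf}$. For a prime $s\nmid N$ we have $T_kT_s=T_{ks}+sT_{k/s}$, where the last term is absent if $s\nmid k$. Let $\T$ be the ring of endomorphisms of $S$ generated by all $T_k$. It acts on $H_1(X_0(N)(\C),\Z)$, and $f\mapsto(t\mapsto a_1(tf))$ is an isomorphism $S(\Z)\to\Hom(\T,\Z)$ \cite[\S12]{di}.

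Let $\mathcal P=\PP^1(\Z/N\Z)$. Two standard generators $\sigma,\tau$ of $\mathrm{SL}_2(\Z)$ act on $\mathcal P$ by
$$(u:v)\sigma=(v:-u),\qquad (u:v)\tau=(v:-u-v).$$
For integers with $av-bu=1$, the symbol $[u:v]=\{b/v,a/u\}\in H$ depends only on $(u:v)\in\mathcal P$.

\begin{theorem}[Manin \cite{man}]\label{thm:manin}
Let $\varphi:\mathcal P\to\Z$ satisfy $\varphi(x)+\varphi(x\sigma)=0$ and $\varphi(x)+\varphi(x\tau)+\varphi(x\tau^2)=0$ for all $x$. Then there is a unique homomorphism $H\to\Z$ with $[x]\mapsto\varphi(x)$.
\end{theorem}

Selberg's bound $\lambda_1\ge3/16$ \cite{sel} implies that the Cayley graphs of the groups $\mathrm{SL}_2(\Z/N\Z)$, for fixed generators of $\mathrm{SL}_2(\Z)$, are expanders \cite[\S\S4.3--4.4]{lub}. Applied to inverse images of subsets of $\mathcal P$, this gives the following.

\begin{theorem}\label{thm:selberg}
There is an absolute constant $h>0$ such that for every $N$ and every $A\subset\mathcal P$ with $|A|\le|\mathcal P|/2$ we have $|A\sigma\setminus A|+|A\tau\setminus A|\ge h|A|$.
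\end{theorem}

Finally we recall $\ell$-adic abelian integrals. For a divisor $D$ of degree zero on $X_0(N)$ over $\overline{\Q}_\ell$ and a regular differential $\omega$, put $\int_D\omega=\langle\omega,\log[D]\rangle$, where $\log$ is the logarithm of $J_0(N)$. The logarithm kills torsion and commutes with homomorphisms of abelian varieties. For $q\in\overline{\Q}_\ell$ with $0<|q|<1$, the Tate curve gives a point
$$x(q)=(\Gm/q^\Z,\mu_N)\in Y_0(N)(\overline{\Q}_\ell),$$
and for $f\in S(\Z)\otimes\Q_\ell$ we have
\begin{equation}\label{eq:tiny}
\int_{x(q)-\infty}\omega_f=\sum_{k\ge1}\frac{a_k(f)}{k}\,q^k .
\end{equation}
This holds also when $\ell\mid N$. Indeed, the standard model of $X_0(N)$ over $\Z$ is smooth along $\infty$, and the Tate curve identifies its completion there with $\operatorname{Spf}\Z[[q]]$ \cite{km}. By the N\'eron property, $x\mapsto[x-\infty]$ sends this formal disc into the formal group of the N\'eron model of $J_0(N)$. There $\log$ is the formal logarithm, so the left side of \eqref{eq:tiny} is a power series without constant term whose differential is $\omega_f$.

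\section{Torsion groups over totally $L$-adic fields}

In this section $L/\Q_\ell$ has ramification index $e$, a residue field with $Q$ elements, and $w$ roots of unity. We write $\m$ for its maximal ideal and $\ord$ for its valuation, with $\ord(L^\times)=\Z$. The main theorem is the following.

\begin{theorem}\label{thm:upper}
Let $K$ be a totally $L$-adic number field of degree at most $d$, and let $E$ be an elliptic curve over $K$.
\begin{itemize}
\item[a)] If $d\ge3$, then $\#E(K)_{\tors}\ll_L(\log d\,\log\log d)^2$.
\item[b)] Every prime $p$ dividing $\#E(K)_{\tors}$ satisfies $p\le C\,(eQ\log 2d+e^2)^2$, where $C$ is an absolute constant.
\end{itemize}
\end{theorem}

We first turn a torsion point into a point of $X_0(N)$ whose conjugates all lie in one residue disc. Then we show that such a point has very large degree.

\begin{definition}
A point $x\in Y_0(N)(K)$ is an \emph{$L$-Tate point} if for every embedding $\iota:K\to\overline{\Q}_\ell$ there is a nonzero $q_\iota\in\m$ with $\iota(x)=x(q_\iota)$.
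\end{definition}

\begin{lemma}\label{lem:local}
Let $E/L$ be an elliptic curve that does not have split multiplicative reduction. Then $\#E(L)_{\tors}\le4(2Q+1)Q^e$, and every prime dividing $\#E(L)_{\tors}$ is at most $2Q+1$.
\end{lemma}

\begin{proof}
We use the filtration $E(L)\supset E_0\supset E_1\supset\cdots$ of \cite[Chapters IV and VII]{sil}. The index of $E_0$ is at most $4$, the group $E_0/E_1$ has at most $2Q+1$ elements, $E_1/E_{e+1}$ has $Q^e$ elements, and $E_{e+1}$ is torsion-free.
\end{proof}

\begin{lemma}\label{lem:tate}
Let $K$ be totally $L$-adic, and suppose that $E/K$ has split multiplicative reduction over $L$ under every embedding $K\to L$. If $E(K)$ has a cyclic subgroup $G$ of order $M$, then $Y_0(N)(K)$ contains an $L$-Tate point for $N=M/\gcd(M,w)$.
\end{lemma}

\begin{proof}
Let $G'\subset G$ be the subgroup of index $N$. Let $x\in Y_0(N)(K)$ be given by $E/G$ together with the kernel of the isogeny dual to $E/G'\to E/G$.

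Fix an embedding $\iota$, and identify $E(L)$ with $L^\times/q^\Z$. Let $\Lambda'\subset\Lambda\subset L^\times$ be the inverse images of $G'$ and $G$. The group $\Lambda$ is finitely generated of rank one, so $\Lambda=\mu_r\times t^\Z$ with $\ord t>0$. As $\mu_r$ injects into $G$, we have $r\mid\gcd(M,w)=|G'|$. Since $G$ is cyclic, this gives $\mu_r\subset\Lambda'$, and hence $\Lambda'=\mu_r\times t^{N\Z}$. The $r$-th power map therefore identifies $E/G'\to E/G$ with the natural map $\Gm/t^{rN\Z}\to\Gm/t^{r\Z}$. Its dual is induced by $z\mapsto z^N$ and has kernel $\mu_N$. Thus $\iota(x)=x(t^r)$.
\end{proof}

\begin{lemma}\label{lem:vanish}
If $x\in Y_0(N)(K)$ is an $L$-Tate point and $f\in S^0\cap S(\Z)$, then
$$\sum_{k\ge1}\frac{a_k(f)}{k}\sum_\iota q_\iota^k=0 .$$
\end{lemma}

\begin{proof}
The divisor $D=\sum_\iota(\iota(x)-\infty)$ is defined over $\Q$. The degeneracy maps give a homomorphism $\Phi:J_0(N)\to A$ over $\Q$, where $A$ is a product of copies of the $A_g$ with $L(g,1)\ne0$, such that the complex span of $\Phi^*H^0(A,\Omega^1)$ contains the differentials of all forms in $S^0$. As $\omega_f$ is defined over $\Q$, it lies in $\Phi^*H^0(A,\Omega^1)$. By Theorem \ref{thm:kl} the point $\Phi([D])$ is torsion, so $\int_D\omega_f=0$. Now apply \eqref{eq:tiny}.
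\end{proof}

The next proposition supplies the forms to which we apply Lemma \ref{lem:vanish}. Its proof is independent of the rest of this section and is given in Section \ref{sec:cycles}.

\begin{proposition}\label{prop:forms}
There is an absolute constant $c_0>0$ with the following property. Let $s$ be a prime not dividing $N$, and let $n$ be a positive integer with $sn\le c_0\sqrt N$. Then there are $f_1,\dots,f_n\in S^0\cap S(\Z)$ with $f_j=q^j+O(q^{n+1})$.
\end{proposition}

\begin{lemma}\label{lem:power}
Let $q_1,\dots,q_d$ be nonzero elements of $\m$, with $d\geq 1$, and put $P_k=\sum_iq_i^k$. Let
$$\kappa=\lfloor e\log_\ell d\rfloor+1,\qquad n=4Q\kappa+16e^2 .$$
Then there are no integers $a_{jk}$ such that
\begin{equation}\label{eq:rel}
\frac{P_j}{j}+\sum_{k>n}a_{jk}\frac{P_k}{k}=0\qquad\text{for }j=1,\dots,n .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:rel} holds. We may assume that $\nu=\ord q_1\ge1$ is the least of the $\ord q_i$. The elements $u_i=q_i/q_1$ are integral. Let $d_0$ be the number of $i$ for which $u_i$ is a unit, so that $1\le d_0\le d$.

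For $k>n$ we have $k\ge16e^2$, and so $\ord k\le e\log_2k\le2e\sqrt k\le k/2$. Hence $\ord(P_k/k)\ge n(\nu-\frac12)$, and \eqref{eq:rel} gives $\ord P_j\ge n(\nu-\frac12)$ for $j\le n$. After division by $q_1^j$ we obtain
$$\ord\Big(\sum_iu_i^j\Big)\ge(n-j)\nu-\frac n2\ge\frac n2-j\qquad(1\le j\le n).$$
Since $n/2\ge2Q\kappa$, it follows that
\begin{equation}\label{eq:cong}
\sum_iu_i^j\equiv0\pmod{\m^\kappa}\qquad\text{for }1\le j\le(2\kappa-1)(Q-1).
\end{equation}

Consider the polynomial
$$B(y)=\sum_{a=\kappa}^{2\kappa-1}\binom{2\kappa-1}{a}y^a(1-y)^{2\kappa-1-a}\in\Z[y].$$
It is divisible by $y^\kappa$, and by the binomial theorem $1-B(y)$ is divisible by $(1-y)^\kappa$. So modulo $\m^\kappa$ the value $B(u_i^{Q-1})$ is $1$ if $u_i$ is a unit and $0$ otherwise. The polynomial $B(y^{Q-1})$ has no constant term and has degree at most $(2\kappa-1)(Q-1)$. By \eqref{eq:cong},
$$d_0\equiv\sum_iB(u_i^{Q-1})\equiv0\pmod{\m^\kappa}.$$
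This is impossible, because $\ord d_0\le e\log_\ell d<\kappa$.
\end{proof}

\begin{proposition}\label{prop:level}
Suppose that $[K:\Q]\le d$ and that $Y_0(N)(K)$ contains an $L$-Tate point. Then for every prime $s\nmid N$,
$$c_0\sqrt N<s\,\big(4eQ\log_2(2d)+16e^2\big).$$
\end{proposition}

\begin{proof}
We may assume that $[K:\Q]=d$. Let $\kappa$ and $n$ be as in Lemma \ref{lem:power}. If $sn\le c_0\sqrt N$, then Lemma \ref{lem:vanish}, applied to the forms of Proposition \ref{prop:forms}, gives the relations \eqref{eq:rel} for the $d$ numbers $q_\iota$. This contradicts Lemma \ref{lem:power}. So $c_0\sqrt N<sn$, and we conclude by noting that $\kappa\le e\log_2(2d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
a) Write $E(K)_{\tors}\simeq\Z/m\Z\times\Z/M\Z$ with $m\mid M$. The Weil pairing shows that $m\mid w$. By Lemma \ref{lem:local} we may assume that $E$ has split multiplicative reduction under every embedding $K\to L$. Lemma \ref{lem:tate} then gives an $L$-Tate point of a level $N$ with $\#E(K)_{\tors}\le w^2N$. The least prime $s\nmid N$ is $O(\log2N)$, so Proposition \ref{prop:level} gives
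$$\sqrt N\ll_L\log2N\cdot\log d .$$
This implies first that $\log 2N\ll_L\log\log d$, and then the stated bound.

b) We may assume that $p>2Q+1$. Then $p\nmid w$, since $w$ is $Q-1$ times a power of $\ell$. By Lemmas \ref{lem:local} and \ref{lem:tate} there is an $L$-Tate point in $Y_0(p)(K)$. Apply Proposition \ref{prop:level} with $s=2$.
\end{proof}

\section{Computations with Manin symbols}\label{sec:cycles}

In this section we prove Proposition \ref{prop:forms}. We first construct integral linear forms on $H$ from closed walks in a graph, and then convert them into cusp forms. For $k\ge1$ put
$$\xi_k=\sum_{\substack{0\le a<k\\(a,k)=1}}\{\infty,a/k\}\in H .$$

\subsection{Closed walks that avoid small symbols}

Fix an integer $t\ge1$ with $2^{-t}<h$, where $h$ is the constant of Theorem \ref{thm:selberg}, and put $c_0=2^{-t-2}$. In this subsection $m$ is an integer with $2\le m\le c_0\sqrt N$, and $M=2^{t+1}m$. Note that $2M^2<N$.

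Let $\mathcal G$ be the graph whose vertices are the orbits of $\tau$ on $\mathcal P$. Each $x\in\mathcal P$ is a directed edge from the orbit of $x$ to the orbit of $x\sigma$, and $x\sigma$ is the reverse edge. For coprime positive integers $u,v$ we have the vertex
$$V(u,v)=\{(u:v),\ (v:-u-v),\ (-u-v:u)\},$$
and we also put $V_0=\{(1:0),(0:1),(1:-1)\}$.

The pairs of coprime positive integers form a binary tree with root $(1,1)$, in which the children of $(u,v)$ are $(u+v,v)$ and $(u,u+v)$. Call $u+v$ the \emph{size} of $(u,v)$. The size of a child is larger than that of its parent, and at most twice as large. From the formula for $\sigma$ one reads off the edges that leave $V(u,v)$:
\begin{itemize}
\item $(v:-u-v)$ ends at $V(u+v,v)$;
\item $(-u-v:u)$ ends at $V(u,u+v)$;
\item $(u:v)$ ends at the vertex of the parent of $(u,v)$, or at $V_0$ if $u=v=1$.
\end{itemize}
The edges that leave $V_0$ are the loops $(1:0)$ and $(0:1)$, and an edge to $V(1,1)$.

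Two primitive vectors of $\Z^2$ with entries of absolute value at most $M$ have the same image in $\mathcal P$ only if they agree up to sign. Indeed, their determinant is then divisible by $N$ and has absolute value at most $2M^2<N$. Consequently the vertices $V(u,v)$ with $u+v\le M$ are distinct from one another and from $V_0$. Let
$$R=\{V_0\}\cup\{V(u,v):u+v\le m\}.$$

\begin{lemma}\label{lem:connected}
The graph obtained from $\mathcal G$ by deleting the vertices in $R$ is connected.
\end{lemma}

\begin{proof}
Call $(u,v)$ a \emph{boundary pair} if it has size greater than $m$ and its parent has size at most $m$. By the description of the edges, the edges that enter $R$ from outside are exactly the edges $(u:v)$ of the boundary pairs, and such an edge starts at $V(u,v)$.

A boundary pair has size at most $2m$, so its descendants in the first $t$ generations have sizes in $(m,M]$. No boundary pair is a descendant of another. These descendants, taken over all boundary pairs, therefore give distinct vertices outside $R$. It follows that a component of $\mathcal G\setminus R$ that contains the vertices of exactly $b$ boundary pairs has at least $2^tb$ vertices.

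Let $A\subset\mathcal P$ be the union of the orbits in this component. Then $A\tau=A$ and
$$|A\sigma\setminus A|=b\le2^{-t}|A|<h|A| .$$
By Theorem \ref{thm:selberg} we have $|A|>|\mathcal P|/2$. Hence there cannot be two components.
\end{proof}

\begin{proposition}\label{prop:functional}
For $2\le m\le c_0\sqrt N$ there is a homomorphism $\varphi_m:H\to\Z$ with $\varphi_m(\xi_k)=0$ for $k<m$ and $\varphi_m(\xi_m)=1$.
\end{proposition}

\begin{proof}
Start at $V(1,m-1)\in R$ and follow the edge $x_1=(-m:1)$ to $V(1,m)$. By Lemma \ref{lem:connected} we can continue along edges $x_2,\dots,x_{r-1}$ to $V(m,m-1)$ without meeting $R$. Return to $V(1,m-1)$ along $x_r=(m:m-1)$. Define
$$\varphi(x)=\#\{i:x_i=x\}-\#\{i:x_i\sigma=x\}.$$
Clearly $\varphi(x)+\varphi(x\sigma)=0$. The sum of $\varphi$ over an orbit of $\tau$ is the number of departures of the walk from that vertex minus the number of arrivals, which is zero. So $\varphi(x)+\varphi(x\tau)+\varphi(x\tau^2)=0$, whether the orbit has one element or three. Let $\varphi_m$ be the homomorphism given by Theorem \ref{thm:manin}.

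Among the edges $x_i$ and $x_i\sigma$, only $x_r=(m:m-1)$ and $x_1\sigma=(1:m)$ end in $R$. The edge $(0:1)$ ends in $R$, and so does $(k:v)$ for coprime $1\le v<k\le m$. Hence $\varphi(0:1)=0$, and for such $k$ and $v$
$$\varphi(k:v)=\begin{cases}1&\text{if }(k,v)=(m,m-1),\\0&\text{otherwise.}\end{cases}$$

In particular $\varphi_m$ vanishes on $\{\infty,0\}=-[0:1]$. Let $a/k$ be a reduced fraction with $0<a<k\le m$. Choose integers $0\le b<v<k$ with $av-bk=1$. Then
$$\{\infty,a/k\}=\{\infty,b/v\}+[k:v].$$
By induction on $k$ we get $\varphi_m\{\infty,a/k\}=0$ for $k<m$, and $\varphi_m\{\infty,a/m\}=\varphi(m:v)$. The last value is $1$ for $a=m-1$ and $0$ for all other $a$.
\end{proof}

\subsection{Cusp forms with prescribed initial coefficients}

\begin{proof}[Proof of Proposition \ref{prop:forms}]
Formula \eqref{eq:hecke} shows that $T_k\xi_1\in\xi_k+\sum_{i<k}\Z\xi_i$. Put
$$\gamma=(T_s-s-1)\xi_1=\sum_{b=1}^{s-1}\{0,b/s\}.$$
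Since $s\nmid N$, the cusps $b/s$ are equivalent to $0$, so $\gamma\in H_1(X_0(N)(\C),\Z)$. By the formula for $T_kT_s$,
\begin{equation}\label{eq:triangular}
T_k\gamma\in\xi_{sk}+\sum_{i<sk}\Z\xi_i .
\end{equation}

Let $1\le j\le n$. Then $2\le sj\le c_0\sqrt N$, so Proposition \ref{prop:functional} gives a homomorphism $\T\to\Z$, $T\mapsto\varphi_{sj}(T\gamma)$. It corresponds to the form
$$F_j=\sum_{k\ge1}\varphi_{sj}(T_k\gamma)\,q^k\in S(\Z),$$
and $F_j=q^j+O(q^{j+1})$ by \eqref{eq:triangular}.

We claim that $F_j\in S^0$. The $T_k$ with $(k,N)=1$ act on each $V_g$ by real scalars, and different $g$ give different systems of scalars. So the projector $\pi_g$ onto $V_g$ belongs to $\T\otimes\R$. Suppose that $L(g,1)=0$. Then the differential of every form in $V_g$ has integral zero along $\xi_1=\{\infty,0\}$. For every $f\in S$ it follows that
$$\int_{\pi_g\gamma}\omega_f=\int_{\xi_1}\omega_{(T_s-s-1)\pi_gf}=0 .$$
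Thus $\pi_g\gamma=0$ in $H_1(X_0(N)(\C),\R)$. Extending $\varphi_{sj}$ linearly, we get $a_k(\pi_gF_j)=\varphi_{sj}(T_k\pi_g\gamma)=0$ for all $k$. So $\pi_gF_j=0$, which proves the claim.

The matrix $(a_k(F_j))_{j,k\le n}$ is triangular with ones on the diagonal. Suitable integral combinations of $F_1,\dots,F_n$ are therefore the required forms.
\end{proof}

\section{Torsion groups over fields with Galois group of bounded exponent, and a lower bound}

\begin{theorem}\label{thm:galois}
Let $K$ be a number field of degree at most $d$, where $d\ge3$, and suppose that the Galois group of its normal closure has exponent dividing $n$. Then every elliptic curve $E/K$ satisfies
$$\#E(K)_{\tors}\ll_n(\log d\,\log\log d)^2 .$$
In particular, if $K$ is a compositum of $r\ge2$ fields of degree at most $k$, then $\#E(K)_{\tors}\ll_k(r\log r)^2$.
\end{theorem}

\begin{proof}
Fix a prime $\ell\nmid n$. It does not divide the order of the Galois group, so it is tamely ramified in the normal closure. A decomposition group at $\ell$ is thus an extension of one cyclic group by another, and has order at most $n^2$. So $K$ is totally $L$-adic, where $L$ is the compositum of the finitely many extensions of $\Q_\ell$ of degree at most $n^2$. Now apply Theorem \ref{thm:upper}. For the last statement, the Galois group embeds in $S_k^r$, so its exponent divides $k!$, and $[K:\Q]\le k^r$.
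\end{proof}

That $Y_1(p)$ has totally $\Q_\ell$-adic points at all follows from a theorem of Moret-Bailly \cite{mb}. The next proof is a quantitative form of his method: one finds a split divisor over $\Q_\ell$ in a linear system defined over $\Q$, and approximates it. Yap \cite{yap} also uses this approximation on the residue disc of $\infty$ in $X_0(p)$.

\begin{theorem}\label{thm:lower}
Let $p\ge17$ be a prime different from $\ell$. There is a number field $K$ of degree at most $p^2\ell^{p+2}$ in which $\ell$ splits completely, and an elliptic curve over $K$ with a $K$-rational point of order $p$. Consequently $T_L(d)\gg_\ell\log d$ for every $L$.
\end{theorem}

\begin{proof}
The curve $X=X_0(p)$ has good reduction at $\ell$, and its genus satisfies $1\le g\le(p+1)/12$. Let $h_i(q)\,dq$, for $1\le i\le g$, be the expansions at $\infty$ of a basis of the regular differentials on its smooth model over $\Z_\ell$. Put $n=2g-1$ and $k=6g$, and define
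$$\Psi:\Z_\ell^n\to\Z_\ell^g,\qquad\Psi(t_1,\dots,t_n)=\Big(\sum_{j=1}^n\int_0^{\ell^2t_j}h_i(q)\,dq\Big)_{1\le i\le g}.$$
This map is given by power series whose coefficients lie in $\Z_\ell$ and tend to zero. Let $t^0=(1,2,\dots,n)$ and $U=t^0+\ell^{k+1}\Z_\ell^n$.

We first show that $\Psi$ is a submersion on $U$ and that
\begin{equation}\label{eq:ball}
\Psi(U)\supset\Psi(t^0)+\ell^{2k+1}\Z_\ell^g .
\end{equation}
The Jacobian matrix at $t^0$ is $W=(\ell^2h_i(\ell^2j))_{i,j}$. Let $(c_i)\in\Z_\ell^g$ be nonzero modulo $\ell$. The reduction of $\sum c_ih_i$ vanishes at $q=0$ to some order $r\le2g-2$. By Weierstrass preparation, $\sum c_ih_i$ is a unit of $\Z_\ell[[q]]$ times a monic polynomial $P$ of degree $r$. The $r$-th finite difference of $t\mapsto P(\ell^2t)$ equals $r!\,\ell^{2r}$, and it is an integral combination of the values at $t=1,\dots,r+1$. So one of these values has $\ell$-adic valuation at most $3r$, and the row vector $(c_i)W$ has an entry of valuation at most $3r+2\le k$.

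Hence $W$ has rank $g$ and its elementary divisors divide $\ell^k$. The Jacobian matrix is constant modulo $\ell^{k+1}$ on $U$, so it has rank $g$ at every point of $U$. Choose a matrix $W'$ over $\Z_\ell$ with $WW'=\ell^kI_g$. For $y\in\Z_\ell^g$,
$$\Psi(t^0+\ell^{k+1}W'y)=\Psi(t^0)+\ell^{2k+1}\big(y+\ell\rho(y)\big),$$
where $\rho$ is given by convergent power series over $\Z_\ell$. The map $y\mapsto y+\ell\rho(y)$ is a bijection of $\Z_\ell^g$ by the contraction principle. This proves \eqref{eq:ball}.

Let $M=\ell^{2k+1}$, and let $Z\subset U^M$ be the set of $(t^{(1)},\dots,t^{(M)})$ with $\sum_a\Psi(t^{(a)})=0$. It is not empty: take $M-1$ blocks equal to $t^0$, and use \eqref{eq:ball} to choose the last one with image $(1-M)\Psi(t^0)$. Since $\Psi$ is open on $U$, each projection $Z\to U^{M-1}$ that forgets one block is open. As $M\ge3$, it follows that the locus where two given coordinates agree, or where a given coordinate vanishes, is closed and nowhere dense in $Z$. So $Z$ has a point whose $m=nM$ coordinates $t_1,\dots,t_m$ are distinct and nonzero.

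Let $D=\sum_{i=1}^mx(\ell^2t_i)$. The class of $D-m\infty$ lies in the kernel of reduction modulo $\ell^2$ in $J_0(p)(\Q_\ell)$, on which the logarithm is injective. Its logarithm is zero by \eqref{eq:tiny}. So $D-m\infty$ is the divisor of a function in $H^0(X,\mathcal O(m\infty))\otimes\Q_\ell$. Approximate this function by an element $F$ of the $\Q$-vector space $H^0(X,\mathcal O(m\infty))$. The points of $D$ are simple zeros, so for a close enough approximation $F$ has $m$ distinct zeros of the form $x(q)$ with $0\ne q\in\ell\Z_\ell$. These are all of its zeros. Any zero $x$ of $F$ is therefore a $\Q_\ell$-Tate point of degree at most $m$.

Let $Y_\mu(p)$ be the fine moduli curve over $\Q$ of elliptic curves $E'$ with an embedding $\mu_p\to E'$. It has degree $(p-1)/2$ over $Y_0(p)$. All its points above $x(q)$, for $0\ne q\in\ell\Z_\ell$, are defined over $\Q_\ell$, because every automorphism of $\mu_p$ is. Let $K$ be the field of definition of a point of $Y_\mu(p)$ above $x$. Then $\ell$ splits completely in $K$, and
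$$[K:\Q]\le\tfrac12(p-1)(2g-1)\ell^{12g+1}\le p^2\ell^{p+2}.$$
If $E'/K$ is the corresponding curve, then $E'/\mu_p$ contains $E'[p]/\mu_p$, which is isomorphic to $\Z/p\Z$ by the Weil pairing.

For the last statement, $K$ is totally $L$-adic for every $L$. For large $d$, take a prime $p$ between $\frac14\log_\ell d$ and $\frac12\log_\ell d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ak} G. I. Arkhipov and A. A. Karatsuba, \emph{On local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981).

\bibitem{bre} F. Breuer, \emph{Torsion bounds for elliptic curves and Drinfeld modules}, J. Number Theory \textbf{130} (2010).

\bibitem{ccs} P. L. Clark, B. Cook and J. Stankewicz, \emph{Torsion points on elliptic curves with complex multiplication}, Int. J. Number Theory \textbf{9} (2013).

\bibitem{dlns} H. B. Daniels, \'A. Lozano-Robledo, F. Najman and A. V. Sutherland, \emph{Torsion subgroups of rational elliptic curves over the compositum of all cubic fields}, Math. Comp. \textbf{87} (2018).

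\bibitem{dehmz} M. Derickx, A. Etropolski, M. van Hoeij, J. S. Morrow and D. Zureick-Brown, \emph{Sporadic cubic torsion}, Algebra Number Theory \textbf{15} (2021).

\bibitem{dn} M. Derickx and F. Najman, \emph{Torsion of elliptic curves over cyclic cubic fields}, Math. Comp. \textbf{88} (2019).

\bibitem{dn2} M. Derickx and F. Najman, \emph{Classification of torsion of elliptic curves over quartic fields}, arXiv:2412.16016.

\bibitem{ds} M. Derickx and M. Stoll, \emph{Prime order torsion on elliptic curves over number fields. Part I: Asymptotics}, arXiv:2505.14109.

\bibitem{di} F. Diamond and J. Im, \emph{Modular forms and modular curves}, in Seminar on Fermat's Last Theorem, CMS Conf. Proc. \textbf{17}, 1995.

\bibitem{fuj} Y. Fujita, \emph{Torsion subgroups of elliptic curves in elementary abelian $2$-extensions of $\Q$}, J. Number Theory \textbf{114} (2005).

\bibitem{kam} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. \textbf{109} (1992).

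\bibitem{kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem{km} N. M. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. \textbf{108}, 1985.

\bibitem{kl} V. A. Kolyvagin and D. Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990).

\bibitem{lub} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Progr. Math. \textbf{125}, 1994.

\bibitem{man} Yu. I. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972).

\bibitem{maz1} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem{maz2} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978).

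\bibitem{mer} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996).

\bibitem{mb} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem. II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem{par} P. Parent, \emph{Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. Reine Angew. Math. \textbf{506} (1999).

\bibitem{sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8}, 1965.

\bibitem{sil} J. H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem{tur} G. C. Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

\bibitem{vdk} J. M. VanderKam, \emph{Linear independence of Hecke operators in the homology of $X_0(N)$}, J. London Math. Soc. \textbf{61} (2000).

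\bibitem{yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.

\end{thebibliography}

\end{document}
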